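\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{Global solutions of the Muskat problem\\ in the unstable regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global analytic solutions of the Muskat problem without surface tension that never leave the Rayleigh-Taylor unstable regime. They are drops of one fluid falling through the other, with arbitrary positive viscosities. We show that a drop can follow a prescribed slow path of ellipses for all times. In particular, there are time-periodic drops, chaotic drops, and drops whose perimeter tends to infinity. We also prove that the circular drop is asymptotically stable in a Banach space of analytic perturbations.
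\end{abstract}

\section{Introduction}

We consider two incompressible fluids that fill a two dimensional porous medium. One of them has density $\rho^-$ and viscosity $\mu^->0$, and occupies a bounded region $\Omega(t)$ which we call the drop. The other has density $\rho^+<\rho^-$ and viscosity $\mu^+>0$, and occupies the rest of the plane. With permeability and gravity equal to 1, the velocities and pressures satisfy Darcy's law
\begin{equation}\label{darcy}
\mu^\pm v^\pm=-\nabla p^\pm-(0,\rho^\pm),\qquad \nabla\cdot v^\pm=0,
\end{equation}
and $v^+$ vanishes at infinity. Let $\Gamma(t)=\partial\Omega(t)$, let $n$ be its outer normal, and let $v_\Gamma$ be its normal velocity. There is no surface tension, so
\begin{equation}\label{bc}
p^+=p^-,\qquad v^+\cdot n=v^-\cdot n=v_\Gamma\qquad\text{on }\Gamma(t).
\end{equation}
This is the Muskat problem \cite{Muskat}. After rescaling, the drop has area $\pi$ and $\rho^--\rho^+=\mu^-+\mu^+$. The only remaining parameter is
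\[
a=\frac{\mu^--\mu^+}{\mu^-+\mu^+}\in(-1,1).
\]

The character of the problem is decided by the Rayleigh-Taylor function
\[
RT=-(\nabla p^--\nabla p^+)\cdot n=(\mu^--\mu^+)v_\Gamma+(\rho^--\rho^+)n_2 .
\]
An interface is in the stable regime if $RT>0$ everywhere on it, and in the unstable regime otherwise. The integral of $RT$ over a closed interface is zero, so a drop is in the unstable regime at all times.

The stable regime has been studied extensively. When $a=0$ it consists of graphs with the denser fluid below. There the problem is locally well posed in Sobolev spaces \cite{CG}, and solutions are global if the slope is less than 1 \cite{Cameron} or a critical norm is small \cite{CL}. In the unstable regime the problem is ill posed in Sobolev spaces \cite{CG,SCH}, and sufficiently smooth solutions with $a=0$ must be analytic wherever $RT\ne0$ \cite{Shi}. Analytic solutions exist for a short time, and the following is known about them.

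\begin{theorem}[\cite{CCFGL,CCFG,CGZ1,CGZ2}]\label{known}
Let $a=0$ and consider unbounded interfaces. There is an open set of stable data in $H^4$ whose solutions enter the unstable regime. There is a solution that enters the unstable regime and later ceases to be $C^4$. There are also analytic solutions that pass from the unstable regime to the stable one and back, and from the stable regime to the unstable one and back.
\end{theorem}

Each of these solutions is followed through the unstable regime for a short time only. Results for long times have required a change in the problem. One can give up the sharp interface and allow mixing \cite{Sz,CCF}. One can also add surface tension, in which case nearly circular drops are globally stable \cite{YT,GGPS,GGHPS}. For \eqref{darcy}--\eqref{bc} itself, the only classical solutions we know of that remain unstable for all time are explicit. They are travelling waves, such as the ellipses of Taylor and Saffman \cite{TS}, and the growing finger of Jacquard and S\'eguier \cite{JS}. Further explicit solutions exist when the flow is driven by sources or by an external strain \cite{Howison,Crowdy,ASN}.

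This leaves open whether the unstable regime has any long time dynamics beyond these examples. We show that it does, for every $a\in(-1,1)$.

Our first result, Theorem \ref{main}, says that a drop can follow a prescribed path of ellipses for all $t\in\RR$, with any prescribed accuracy, if the path is traversed slowly enough. The path may be any smooth curve of ellipses of bounded aspect ratio, or any smooth curve of ellipses with horizontal and vertical axes. There is no forcing, and the drop need not be nearly circular. It follows that any two ellipses of equal area are joined by a solution, and that any infinite sequence drawn from finitely many ellipses can be visited in order. There is also a solution that tends to a disc as $t\to-\infty$ and whose perimeter tends to infinity as $t\to\infty$, while it remains analytic. Unbounded growth has been shown for smooth densities, conditionally on global regularity \cite{KY}, and for interfaces in Stokes flow \cite{GGHSY}. We also obtain time-periodic drops of every period.

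Our second result, Theorem \ref{stability}, says that the circular drop is asymptotically stable without surface tension. It applies to an open set of data in a Banach space of analytic curves. The hypothesis is that the Cauchy transform of the initial drop continues analytically, with a small decaying derivative, to a half-strip below the drop.

Several ingredients are classical. The Schwarz function formulation of the two-phase problem appears in \cite{Howison,Crowdy,ASN}. When $\mu^-=0$, the Cauchy transform obeys a linear equation, an observation that goes back to Richardson \cite{Richardson}. In that integrable case, explicit bubbles that converge without surface tension were found in \cite{VM}. The idea that perturbations of a moving circle can be swept to its rear appears, for a regularized linear problem, in \cite{EMS}. When both viscosities are positive, the equation for the Cauchy transform is nonlinear and loses a derivative. The main new step is an inverse for its linearization at any ellipse that is bounded uniformly in time and loses neither derivatives nor domain of analyticity.

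The paper is organized as follows. In Section \ref{SecEq} we derive the equation for the Cauchy transform and explain the mechanism behind our results. We state and prove them in Section \ref{SecMain}. Section \ref{SecDisc} contains open problems.

\section{An equation for the Cauchy transform}\label{SecEq}

We identify $\RR^2$ with $\CC$. Primes on holomorphic functions denote complex derivatives, and $W^*(w)=\overline{W(\bar w)}$. By an \emph{analytic solution} we mean a solution of \eqref{darcy}--\eqref{bc} whose interface is a Jordan curve with a regular parametrization that is, locally in time, $C^1$ in $t$ with values in the bounded holomorphic functions near the unit circle.

Let $\tau=in$ be the unit tangent. The Schwarz function $S(\zeta,t)$ is the holomorphic function near $\Gamma(t)$ that equals $\bar\zeta$ on $\Gamma(t)$. The functions $U^\pm=\overline{v^\pm}$ are holomorphic in the two phases. On $\Gamma$ we have
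\[
S'=\bar\tau^2,\qquad \tau S_t=2iv_\Gamma,\qquad \tau U^\pm=v^\pm\cdot\tau+i\,v^\pm\cdot n .
\]
Up to an additive constant in the pressure, \eqref{bc} is equivalent to
\begin{align}
S_t&=U^--S'\,\overline{U^-},\label{S1}\\
S_t&=(1-a)U^+-(1+a)S'\,\overline{U^-}+i(1-S')\label{S2}
\end{align}
on $\Gamma$. To see this, multiply both by $\tau$. Then \eqref{S1} says $v_\Gamma=v^-\cdot n$, and the imaginary part of \eqref{S2} gives $v_\Gamma=v^+\cdot n$. Its real part is $(1-a)v^+\cdot\tau-(1+a)v^-\cdot\tau=2\tau_2$, which says that $p^+-p^-$ is constant along $\Gamma$.

For $\zeta\in\Omega$ define
\[
\Pi g(\zeta)=\frac1{2\pi i}\oint_\Gamma\frac{g(\xi)}{\xi-\zeta}\,d\xi,\qquad s=\Pi S,\qquad q=s',\qquad KW=\Pi\big[S'\,W^*(S)\big].
\]
The operator $K$ is conjugate-linear, and it maps a constant $\bar b$ to $bq$. We call $s$ the Cauchy transform of the drop, since $s(\zeta)=\bar\zeta-\frac1\pi\int_\Omega(\zeta-\xi)^{-1}dA(\xi)$. Write $U=U^-$. Applying $\Pi$ to \eqref{S1} and \eqref{S2} eliminates $U^+$ and gives
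\begin{equation}\label{lab}
s_t=U-KU,\qquad U+aKU=i(1-q).
\end{equation}

We now place the origin at a moving point $c(t)$, chosen so that $s(0,t)=0$ in the new coordinates. As we show below, $q$ then determines the drop, and we write $K_q$ for $K$. Define $U$, $b\in\CC$ and $N(q)$ by
\begin{equation}\label{defN}
\begin{gathered}
U+aK_qU=i(1-q),\qquad \bar b-q(0)b=(U-K_qU)(0),\\
N(q)=U-K_qU+bq-\bar b .
\end{gathered}
\end{equation}
Then $N(q)(0)=0$, and \eqref{lab} becomes
\begin{equation}\label{eq}
q_t=N(q)',\qquad \dot c=b .
\end{equation}
In terms of $W=U-\bar b$ we have
\begin{equation}\label{W}
N(q)=W-K_qW,\qquad W+aK_qW=i-\bar b-(i+ab)q .
\end{equation}

Constant functions $q$ correspond to ellipses. For $|e|<1$ let $E_e$ be the ellipse of area $\pi$ whose exterior is the image of $\{|u|>1\}$ under
\[
Z_e(u)=r_e\Big(u+\frac{\bar e}{u}\Big),\qquad r_e=(1-|e|^2)^{-1/2}.
\]
Its aspect ratio is $(1+|e|)/(1-|e|)$, and its axes are horizontal and vertical when $e$ is real. Its Schwarz function is
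\begin{equation}\label{Se}
S_e(\zeta)=e\zeta+\frac1{r_eu},\qquad \zeta=Z_e(u),
\end{equation}
so $q=e$.

We call a bounded convex domain $D$ \emph{admissible} for $e$ if it contains the closure of $E_e$, and $\zeta\mapsto\overline{S_e(\zeta)}$ maps $\overline D\setminus E_e$ into $D$. Let $X(D)$ be the space of holomorphic functions on $D$ with finite norm
\[
\|f\|=\sup_D|f|+\sup_D d^{1/2}|f'|,\qquad d(\zeta)=\dist(\zeta,\partial D).
\]
By the Hardy--Littlewood lemma, this is equivalent to the $C^{1/2}(\overline D)$ norm. Let $\cP_n$ be the space of polynomials of degree at most $n$. All operators below are linear over $\RR$, and an integer $k\ge2$ is fixed throughout.

\begin{lemma}\label{shape}
Let $D$ be admissible for $e$, and let $X$ be $H^\infty(D)$ or $X(D)$. The following hold for $q$ near $e$ in $X$.
\begin{itemize}
\item[(i)] There is a drop $\Omega[q]$ of area $\pi$ with $\Pi S=s:=\int_0^\zeta q$, bounded by an analytic curve $Z[q](\{|u|=1\})$, where $Z[e]=Z_e$. There is a closed ellipse $F\subset E_e$, which may be taken as close to $E_e$ as we wish, such that $S-s$ is holomorphic outside $F$ and vanishes at infinity. Both $Z[q]$, as a bounded holomorphic function near the unit circle, and $S-s\in H^\infty(\CC\setminus F)$ depend smoothly on the restriction of $q$ to a relatively compact subdomain of $D$.
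\item[(ii)] $K_q$ is a bounded operator on $X$ that depends smoothly on $q$. The operator $K_e$ is bounded from $H^\infty(D)$ to $H^\infty(D')$ for some neighborhood $D'$ of $\overline D$. For $\vartheta\in[-1,1]$, the operator $1+\vartheta K_e$ is invertible on $X$ and on each $\cP_n$.
\item[(iii)] $b$, $W$ and $N$ are smooth functions of $q$, and $W=N=0$ at $q=e$. Let $b_e$ be the value of $b$ at $q=e$, and let $V_e=i+ab_e$. Then
\begin{equation}\label{V}
V_e+a\bar e\,\overline{V_e}=i(1-a),
\end{equation}
so $V_e\ne0$, and up to a constant function
\begin{equation}\label{DN}
DN(e)\varphi=-(1-K_e)(1+aK_e)^{-1}(V_e\varphi).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $\varrho>1$ so close to 1 that $\varrho^2|e|<1$ and $Z_e$ maps $\{1/\varrho\le|u|\le\varrho\}$ into $D$. We look for $Z(u)=ru+\sum_{n\ge0}\alpha_nu^{-n}$, with $r\in\RR$ and $\sum|\alpha_n|\varrho^n<\infty$, such that
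\begin{equation}\label{IFT}
\sum_{n\ge0}\bar\alpha_nu^n=[s\circ Z]_{\ge0},\qquad r^2-\sum_{n\ge1}n|\alpha_n|^2=1 .
\end{equation}
Here $[\,\cdot\,]_{\ge0}$ keeps the nonnegative powers of a Laurent series. We regard the first equation in the Wiener algebra of the circle $|u|=\varrho$. By Wiener's lemma and Cauchy's formula, $s\circ Z$ is a smooth function of $(s,Z)$ with values in that algebra.

For $q=e$ we have $[s\circ Z]_{\ge0}=e(ru+\alpha_0)$, and $Z_e$ is a solution. The derivative of \eqref{IFT} in $Z$ at this point is invertible. This is clear on the coefficients $\alpha_n$ with $n\ne1$. On $(r,\alpha_1)$, an element $(\dot r,\dot\alpha_1)$ of the kernel satisfies $\overline{\dot\alpha_1}=e\dot r$ and $\dot r=|e|^2\dot r$, so it vanishes. The implicit function theorem now gives $Z=Z[q]$. By local uniqueness, the solutions obtained from nearby values of $e$ agree.

Fix $1<\varrho_2<\varrho_1<\varrho$. Since $Z$ is close to $Z_e$, it is univalent on $\{|u|>1/\varrho_1\}$. Its image contains $Z_e(\{|u|\ge1/\varrho_2\})$, and we take $F=\CC\setminus Z_e(\{|u|>1/\varrho_2\})$. By the second equation in \eqref{IFT}, the image of the unit circle encloses area $\pi$. The Schwarz function of this curve satisfies $S(Z(u))=r/u+\sum\bar\alpha_nu^n$. By the first equation, $(S-s)\circ Z$ contains only negative powers of $u$. So $S-s$ extends to the exterior of $F$ and vanishes at infinity, which gives $\Pi S=s$. The smooth dependence follows from that of $Z$.

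(ii) By (i), $S=s+(S-s)$ is holomorphic in $D\setminus F$. If $F$ is close to $E_e$ and $q$ is close to $e$, admissibility shows that $\overline S$ maps $D\setminus F$ into a fixed compact subset of $D$. For $W\in H^\infty(D)$, the function $g=S'W^*(S)$ is therefore holomorphic in $D\setminus F$. If $\gamma$ is any contour in $D\setminus F$ that surrounds $F$, then
\begin{equation}\label{Kformula}
K_qW(\zeta)=\frac1{2\pi i}\oint_\gamma\frac{g(\xi)}{\xi-\zeta}\,d\xi+
\begin{cases}0,&\zeta\text{ inside }\gamma,\\ g(\zeta),&\zeta\text{ outside }\gamma.\end{cases}
\end{equation}
Away from $F$, the function $g$ is the product of $q+(S-s)'$ and the Lipschitz function $W^*(S)$. Both factors depend smoothly on $q$, the second by Cauchy's formula for $W$. Using \eqref{Kformula} with two disjoint contours, we obtain the first claim. The second follows because $S_e$ is holomorphic on all of $\CC\setminus F$. In particular, $K_e$ is compact on $X$.

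Since $S_e=e\zeta+O(1/\zeta)$, the function $K_e(\alpha\zeta^n)$ is a polynomial of the form $\bar\alpha e^{n+1}\zeta^n$ plus lower order terms. As $|e|<1$, the operator $1+\vartheta K_e$ is bijective on each $\cP_n$. Its range in $X$ is closed and contains the polynomials. By Runge's theorem it contains $K_ef$ for every $f\in X$, and hence it contains $f=(1+\vartheta K_e)f-\vartheta K_ef$. So $1+\vartheta K_e$ is onto, and it is invertible by the Fredholm alternative.

(iii) Smoothness follows from (ii), \eqref{defN} and $|q(0)|<1$. At $q=e$ the function $U$ is constant and $b=\overline U$, so $W=N=0$. The second identity in \eqref{W} then reads $i-\bar b_e=eV_e$, which gives \eqref{V}. We obtain \eqref{DN} by differentiating \eqref{W} at $q=e$, where $W=0$, and using that $K_e$ maps constants to constants.
\end{proof}

Next we check that nothing was lost in passing to \eqref{eq}.

\begin{lemma}\label{back}
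Suppose that $q(t)$ satisfies the hypotheses of Lemma \ref{shape} at each time, is $C^1$ in $t$ on compact subsets of its domain, and solves \eqref{eq}. Then $\Omega(t)=c(t)+\Omega[q(t)]$ is an analytic solution of \eqref{darcy}--\eqref{bc}.
\end{lemma}

\begin{proof}
Since $N(q)(0)=0$, we have $s_t=N(q)$ in the moving frame. So \eqref{lab} holds in the original frame. Set $v^-=\overline U$ and $f=v_\Gamma-v^-\cdot n$. On $\Gamma$ we have $S_t-U+S'\overline U=2i\bar\tau f$, and $\Pi$ annihilates the left-hand side. Hence the single layer potential $\oint_\Gamma f(\xi)\log|\zeta-\xi|\,|d\xi|$ is constant in $\Omega$. The area is constant and $\nabla\cdot v^-=0$, so $f$ has mean zero and the potential is bounded at infinity. It is therefore constant outside $\Omega$ as well, and the jump relation gives $f=0$. This proves \eqref{S1}.

Now define $U^+$ near $\Gamma$ by \eqref{S2}, with $U^*(S)$ in place of $\overline{U^-}$. By \eqref{lab} we have $\Pi U^+=0$, so $U^+$ extends holomorphically to the exterior and vanishes at infinity. Moreover $\oint_\Gamma U^+d\zeta=0$, because $\oint_\Gamma S\,d\zeta=2\pi i$ is constant in time and the other terms in \eqref{S2} are derivatives of single-valued functions. So \eqref{darcy} defines single-valued pressures. Finally, \eqref{S1} and \eqref{S2} give \eqref{bc} once we adjust an additive constant.
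\end{proof}

The mechanism behind our results can be seen at the disc. There $K_0=0$ and $V_0=im$, where $m=1-a$, so the linearization of \eqref{eq} is
\begin{equation}\label{lin}
\varphi_t+im\varphi'=0,\qquad\text{that is,}\qquad\varphi(\zeta,t)=\varphi(\zeta-imt,0).
\end{equation}
Thus the shape at time $t$ is given by the analytic continuation of the initial Cauchy transform to a region at distance $mt$ below the drop. This explains why the problem is ill posed. It also suggests that the drop will converge if this continuation decays, and that we can prescribe its future by prescribing the continuation. We now prove that both statements survive in the nonlinear problem.

\section{Statement and proof of the main results}\label{SecMain}

The proof of our first result, Theorem \ref{main}, rests on two lemmas about linear equations. Let $P$ be an open convex polygon that contains the origin and has no vertical side. Write $X=X(P)$ and $If(\xi)=\int_0^\xi f$. Let $\cX$ be the Banach space of continuous functions $f$ on $\overline P\times\RR$ with $\sup_t\|f(\cdot,t)\|_X<\infty$.

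\begin{lemma}\label{transport}
For each $\kappa>0$ there is a bounded operator $\cT$ on $\cX$, commuting with time translations, such that $\varphi=\cT f$ solves
\[
\varphi_t+i\kappa\varphi'=f'-\ell'\qquad\text{in }P\times\RR .
\]
Here $\ell(\cdot,t)\in\cP_1$ agrees with $f(\cdot,t)$ at the leftmost and rightmost vertices of $P$.
\end{lemma}

\begin{proof}
Assume $\|f\|_\cX\le1$ and let $g=f-\ell$. The two vertices split $\partial P$ into an upper arc $\gamma_+$ and a lower arc $\gamma_-$. Then $g=g_++g_-$ in $P$, where
\[
g_\pm(\xi,t)=\frac1{2\pi i}\int_{\gamma_\pm}\frac{g(z,t)}{z-\xi}\,dz
\]
is holomorphic off $\gamma_\pm$. With $d_\pm=\dist(\xi,\gamma_\pm)$, we claim that
\begin{equation}\label{gpm}
|g_\pm^{(j)}(\xi,t)|\le C\min\{d_\pm^{1/2-j},\,d_\pm^{-1-j}\},\qquad j=1,2 .
\end{equation}
The second bound is immediate. For the first, let $z_0\in\gamma_\pm$ be a point closest to $\xi$. The contribution of $g(z)-g(z_0)$ is at most $C\int_{\gamma_\pm}|z-\xi|^{-1/2-j}|dz|\le Cd_\pm^{1/2-j}$. The contribution of $g(z_0)$ can be integrated exactly. It is at most $C|g(z_0)|\sum|\xi-z_*|^{-j}$, where $z_*$ runs over the two endpoints. Since $g(z_*)=0$, we have $|g(z_0)|\le C|\xi-z_*|^{1/2}$, and \eqref{gpm} follows.

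We integrate $g_+$ from the past and $g_-$ from the future:
\[
\cT f(\xi,t)=\int_0^\infty g_+'(\xi-i\kappa y,t-y)\,dy-\int_0^\infty g_-'(\xi+i\kappa y,t+y)\,dy .
\]
Since $P$ has no vertical side, $\gamma_\pm$ are Lipschitz graphs over the real axis. Hence
\[
\dist(\xi\mp i\kappa y,\gamma_\pm)\ge C^{-1}(d(\xi)+y)\qquad\text{for }\xi\in\overline P,\ y\ge0 .
\]
By \eqref{gpm} and dominated convergence, $\cT f$ is bounded and continuous on $\overline P\times\RR$, and
\[
|(\cT f)'|\le C\int_0^\infty(d+y)^{-3/2}\,dy\le Cd^{-1/2}.
\]
To check the equation, change variables to $t\mp y$ in the two integrals and differentiate in $t$.
\end{proof}

\begin{lemma}\label{inverse}
Let $\cA=-i\kappa+\cC$, where $\kappa>0$ and $\cC$ is bounded from $H^\infty(P)$ to $H^\infty(P')$ for a neighborhood $P'$ of $\overline P$. Assume that $\cA$ is invertible on $X$ and maps each $\cP_n$ into itself. Then there is a bounded operator $\cR$ on $\cX$, commuting with time translations, such that $\varphi=\cR f$ solves
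\[
\varphi_t=(\cA\varphi+f)'\qquad\text{in }P\times\RR .
\]
\end{lemma}

\begin{proof}
Write $L\varphi=(\cA\varphi)'$. We first solve the equation up to a polynomial. Represent $\cC\varphi$ by Cauchy's formula on a contour in $P'$ around $\overline P$, and approximate the kernel by polynomials using Runge's theorem. This gives an integer $n$ and a bounded operator $\cC_0:H^\infty(P)\to\cP_n$ with $\|(\cC-\cC_0)\cT\|\le\frac12$ on $\cX$. Let $h$ solve $h-(\cC-\cC_0)\cT h=f$. Then Lemma \ref{transport} gives
\[
(\partial_t-L)\cT h=f'-r,
\]
where $r$ is a continuous $\cP_n$-valued function of $t$, linear in $f$ and bounded by $C\|f\|_\cX$.

It remains to solve $(\partial_t-L)\psi=r$. We treat low and high time frequencies separately. The operator $J=\cA^{-1}I$ is bounded on $X$ and satisfies $LJ=1$. Choose $\omega_0>0$ with $\omega_0\|J\|<1$. Let $\chi$ be a real even Schwartz function whose Fourier transform equals 1 near the origin and is supported in $[-\omega_0,\omega_0]$. Bernstein's inequality gives $\|\chi^{(j)}\|_{L^1}\le\omega_0^j\|\chi\|_{L^1}$, so the series
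\[
\psi_1=-\sum_{j\ge0}J^{j+1}\big(\chi^{(j)}*r\big)
\]
converges in $X$, uniformly in $t$, together with its time derivative. Here the convolutions are in time. The sum for $(\partial_t-L)\psi_1$ telescopes to $\chi*r$.

Next, let $\theta_j$ be the real function with Fourier transform $(1-\hat\chi(\omega))(i\omega)^{-j-1}$. This transform is in $H^1(\RR)$, so $\theta_j\in L^1(\RR)$. Set
\[
\psi_2=\sum_{j=0}^nL^j(\theta_j*r).
\]
The operator $L$ lowers the degree of polynomials, so $L^{n+1}=0$ on $\cP_n$. The sum for $(\partial_t-L)\psi_2$ therefore telescopes to $r-\chi*r$. We take $\cR f=\cT h+\psi_1+\psi_2$.
\end{proof}

We say that a solution is \emph{$\eta$-close to $E_e$} at time $t$ if $\Gamma(t)$ is parametrized by $c(t)+Z(u,t)$, $|u|=1$, with
\[
\|Z(\cdot,t)-Z_e\|_{C^k}\le\eta\qquad\text{and}\qquad|\dot c(t)-b_e|\le\eta .
\]
We can now state and prove our first main result.

\begin{theorem}\label{main}
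Let $a\in(-1,1)$. Let $e:\RR\to\{|e|<1\}$ be a smooth curve that is either real-valued or satisfies $\sup|e|<1$, and let $\eta:\RR\to(0,\infty)$ be continuous. Then there is a continuous $\delta:\RR\to(0,\infty)$ with the following property. For every $\sigma\in C^1(\RR)$ with $|\dot\sigma(t)|\le\delta(\sigma(t))$, there is an analytic solution $\Omega(t)$ of \eqref{darcy}--\eqref{bc}, defined for all $t\in\RR$, that is $\eta(\sigma(t))$-close to $E_{e(\sigma(t))}$ at each time $t$. If $\sigma$ has period $T$, then $\Omega(t+T)$ is a translate of $\Omega(t)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the domains.} If $e$ is real-valued, let $P$ be the square with vertices $\pm1,\pm i$. Otherwise let $P$ be the regular polygon whose vertices are the $4n$-th roots of unity, with $\cos(\pi/4n)>\sup|e|$. Neither has a vertical side. Set
\[
\lambda(\sigma)=\Lambda(\sigma)\frac{V_{e(\sigma)}}{i|V_{e(\sigma)}|},\qquad D_\sigma=\lambda(\sigma)P,
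\]
with $\Lambda>0$ smooth. If $e$ is real, then \eqref{V} gives $V_e=i(1-a)/(1-ae)$, so $\lambda>0$. In both cases $\zeta\mapsto\bar e\bar\zeta$ maps $\overline{D_\sigma}$ into $D_\sigma$. By \eqref{Se} we have $|S_e(\zeta)-e\zeta|\le1$ outside $E_e$. So we can choose $\Lambda$ large enough that $D_\sigma$ is admissible for $e(\sigma)$, for every $\sigma$.

\emph{Step 2: the equation on $P$.} We look for a solution of \eqref{eq} of the form
\[
q(\zeta,t)=e(\sigma(t))+\varphi\big(\zeta/\lambda(\sigma(t)),t\big),
\]
and identify functions on $D_\sigma$ with functions on $P$ through $\zeta=\lambda\xi$. Since $\xi\varphi'=(\xi\varphi-I\varphi)'$, Lemma \ref{shape}(iii) turns \eqref{eq} into
\begin{equation}\label{eqP}
\varphi_t=\Big(\cA_\sigma\varphi+\cQ_\sigma(\varphi)+\dot\sigma\,\frac{\lambda_\sigma}{\lambda}(\xi\varphi-I\varphi)-\dot\sigma\,e_\sigma\xi\Big)'.
\end{equation}
Here $\lambda_\sigma$ and $e_\sigma$ are derivatives in $\sigma$, and
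\begin{align*}
\cA_\sigma\varphi&=-\lambda^{-1}(1-K_e)(1+aK_e)^{-1}(V_e\varphi),\\
\cQ_\sigma(\varphi)&=\lambda^{-1}\big(N(e+\varphi)-DN(e)\varphi\big).
\end{align*}
We can write
\[
\cA_\sigma\varphi=-i\frac{|V_e|}{\Lambda}\varphi+\frac{1+a}{\lambda}K_e(1+aK_e)^{-1}(V_e\varphi),
\]
so $\cA_\sigma$ satisfies the hypotheses of Lemma \ref{inverse}, by Lemma \ref{shape}(ii).

In the proof of Lemma \ref{shape}, once functions are transferred to $P$, the parameters $e$ and $\lambda$ enter only through smooth coefficients and through the evaluation of holomorphic functions on compact subsets of their domains. That lemma therefore holds with smooth dependence on $\sigma$. In particular, $\cA_\sigma$ is continuous in $\sigma$ in operator norm. Since the lemma also holds in the supremum norm, all terms inside the bracket in \eqref{eqP} are continuous on $\overline P\times\RR$ when $\varphi$ is.

If $\cR$ is given by Lemma \ref{inverse} for $\cA_{\sigma_0}$, then $\cR(1-(\cA_\sigma-\cA_{\sigma_0})\cR)^{-1}$ has the same property for $\cA_\sigma$ when $\sigma$ is near $\sigma_0$. Hence there is a continuous function $M(\sigma)\ge1$ such that the following hold for each $\sigma$.
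\begin{itemize}
\item The conclusion of Lemma \ref{inverse} holds for $\cA_\sigma$, with an operator $\cR_\sigma$ of norm at most $M$.
\item If $\|\varphi_1\|,\|\varphi_2\|\le1/M$, then
\[
\|\cQ_\sigma(\varphi_1)-\cQ_\sigma(\varphi_2)\|\le M(\|\varphi_1\|+\|\varphi_2\|)\|\varphi_1-\varphi_2\|.
\]
\item If $\|\varphi\|\le1/M$, then $\|Z[e+\varphi]-Z_e\|_{C^k}+|b-b_e|\le M\|\varphi\|$.
\end{itemize}
Choose a continuous $w(\sigma)>0$ with $256M^3w\le1$ and $4M^2w\le\eta$.

\emph{Step 3: an approximate inverse.} Take a locally finite cover of $\RR$ by bounded open intervals $I_j$, and points $\sigma_j\in I_j$. Choose the intervals so short that on each $I_j$ the functions $M$ and $w$ vary by at most a factor of 2, and
\[
\|\cA_\sigma-\cA_{\sigma_j}\|\le\frac1{32M(\sigma)} .
\]
Let $\chi_j$ be a smooth partition of unity with $\chi_j$ compactly supported in $I_j$. Let $0\le\tilde\chi_j\le1$ be continuous, supported in $I_j$, and equal to 1 on the support of $\chi_j$. None of these choices depends on the function $\sigma(t)$.

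For $f$ continuous on $\overline P\times\RR$ and holomorphic in $\xi$, let
\[
\|f\|_w=\sup_t\frac{\|f(\cdot,t)\|_X}{w(\sigma(t))}.
\]
Define
\[
\varphi_j=\cR_{\sigma_j}\big[\tilde\chi_j(\sigma(t))f\big],\qquad \mathcal Gf=\sum_j\chi_j(\sigma(t))\,\varphi_j .
\]
Whenever $\sigma(t)\in I_j$, we have $\|\varphi_j(t)\|\le4Mw\|f\|_w$, with $M$ and $w$ evaluated at $\sigma(t)$. So $\mathcal Gf$ obeys the same bound at all times. Moreover,
\[
(\mathcal Gf)_t=(\cA_\sigma\mathcal Gf+f+\mathcal Ef)',\qquad
\mathcal Ef=\sum_j\chi_j(\cA_{\sigma_j}-\cA_\sigma)\varphi_j+\dot\sigma\sum_j\frac{d\chi_j}{d\sigma}I\varphi_j .
\]
The first sum in $\mathcal Ef$ has $\|\cdot\|_w$ norm at most $\frac18\|f\|_w$.

\emph{Step 4: the fixed point.} The function $\varphi=\mathcal Gf$ solves \eqref{eqP} if
\begin{equation}\label{fix}
f=-\mathcal Ef+\cQ_\sigma(\mathcal Gf)+\dot\sigma\,\frac{\lambda_\sigma}{\lambda}(\xi-I)\mathcal Gf-\dot\sigma\,e_\sigma\xi .
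\end{equation}
On the ball $\|f\|_w\le1$ we have $\|\mathcal Gf(t)\|\le4Mw\le1/M$. There the map $f\mapsto\cQ_\sigma(\mathcal Gf)$ has Lipschitz constant at most $\sup32M^3w\le\frac18$. All the terms not yet estimated contain the factor $\dot\sigma$, multiplied by a quantity that is bounded locally in $\sigma$. So we can choose a continuous $\delta(\sigma)>0$ such that, if $|\dot\sigma|\le\delta(\sigma)$, those terms that are linear in $f$ have total operator norm at most $\frac14$, and $\|\dot\sigma e_\sigma\xi\|_w\le\frac12$.

The right-hand side of \eqref{fix} is then a contraction of the unit ball, with constant $\frac12$. Its fixed point gives a solution of \eqref{eqP} with $\|\varphi(t)\|\le4Mw$. By \eqref{eqP}, this solution is $C^1$ in $t$ inside $P$. Lemma \ref{back} gives an analytic solution of the Muskat problem, which is $4M^2w$-close, and hence $\eta$-close, to $E_{e(\sigma(t))}$.

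If $\sigma$ has period $T$, then \eqref{fix} commutes with translation by $T$. The fixed point is unique, so it has period $T$, and so does $q$.
\end{proof}

\begin{corollary}\label{cor}
For each $a\in(-1,1)$ there are analytic solutions, defined for all $t\in\RR$, with each of the following behaviours. Shapes are compared in $C^k$, up to translation.
\begin{itemize}
\item[(i)] The drop tends to any given ellipse of area $\pi$ as $t\to-\infty$, and to any other as $t\to\infty$.
\item[(ii)] The drop tends to a disc as $t\to-\infty$, and its diameter and perimeter tend to infinity as $t\to\infty$.
\item[(iii)] Given $\eta>0$ and ellipses $E_{e_1},\dots,E_{e_n}$, there is $T>0$ such that every sequence $(j_l)_{l\in\mathbb Z}$ in $\{1,\dots,n\}$ is realized by a drop that is $\eta$-close to $E_{e_{j_l}}$ at time $lT$ for all $l$. Periodic sequences are realized by drops with periodic shape.
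\item[(iv)] The shape is periodic with any given minimal period $T>0$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), take $e(\sigma)$ constant for $\sigma\le0$ and for $\sigma\ge1$. For (ii), take $e(\sigma)$ real, equal to 0 for $\sigma\le0$, and tending to $-1$ as $\sigma\to\infty$. In both cases let $\eta(\sigma)\to0$ as $|\sigma|\to\infty$, and let $\sigma(t)$ be the increasing bijection of $\RR$ that solves $\dot\sigma=\min\{1,\delta(\sigma)\}$ with $\sigma(0)=0$.

For (iii), take a curve with $e(j)=e_j$ and $\sup|e|<1$. Let $\sigma(t)$ move from $j_l$ to $j_{l+1}$ during $[lT,(l+1)T]$ along a fixed smooth ramp. If $T$ is large, then $|\dot\sigma|\le\min_{[1,n]}\delta$.

For (iv), take $e=0$, let $P$ be the square, and let $\lambda=2$. By \eqref{lin}, the function
\[
\varphi_0=\eps\exp\Big(\frac{2\pi(\lambda\xi-imt)}{mT}\Big)
\]
solves $\varphi_t=(\cA\varphi)'$. For small $\eps$, the equation $\varphi=\varphi_0+\cR\cQ(\varphi)$ has a unique solution in the ball of radius $2\|\varphi_0\|_\cX$ in $\cX$. This solution solves \eqref{eqP}, and it has period $T$ by uniqueness. Since $\varphi=\varphi_0+O(\eps^2)$, its minimal period is $T$. For drops this close to a disc, the normalization $s(0)=0$ fixes the origin, so the shape has minimal period $T$ as well.
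\end{proof}

We turn to the stability of the disc. Let $B_R=\{|\zeta|<R\}$, and let
\[
H_R=\{\zeta:\dist(\zeta,-i[0,\infty))<R\}
\]
be the half-strip swept by $B_R$ as it moves down. Fix $1<R_1<R_2<R$ and $\beta\in(1,2]$. We use Lemma \ref{shape} with $e=0$, $D=B_{R_1}$ and $F=\overline{B_{r_0}}$, where $1/R_1<r_0<1$. For $t\ge0$ define
\begin{gather*}
\theta(t)=\tfrac12(R_2-R_1)\big(1-(1+t)^{1-\beta}\big),\qquad D_t=H_{R_2-\theta(t)},\\
d(\zeta,t)=\dist(\zeta,\partial D_t),\qquad w(\zeta,t)=(2R+mt-\operatorname{Im}\zeta)^{-\beta},\\
\|q\|_t=\sup_{D_t}w^{-1}\big(|q|+d^{1/2}|q'|\big).
\end{gather*}
On $H_R$, the weight $w$ is comparable to $(1+t+|\zeta|)^{-\beta}$. We write $\nu=(1+t)^{-\beta}$, which is a constant multiple of $\dot\theta$. The constants below do not depend on $t$.

\begin{lemma}\label{column}
If $\|q_1\|_t$ and $\|q_2\|_t$ are small enough and $W\in H^\infty(B_{R_1})$, then $K_{q_j}W$ extends to $D_t$ for $j=1,2$, and
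\[
\|K_{q_1}W-K_{q_2}W\|_t\le C\|W\|_{H^\infty(B_{R_1})}\|q_1-q_2\|_t .
\]
\end{lemma}

\begin{proof}
Assume $\|W\|_{H^\infty(B_{R_1})}=1$ and let $\delta=\|q_1-q_2\|_t$. Let $S_j$ be the Schwarz function of $\Omega[q_j]$, and let $\Delta=S_1-S_2$. Fix $r_1\in(r_0,1)$.

On $B_{R_1}$ we have $|q_1-q_2|\le C\nu\delta$. By Lemma \ref{shape}(i), on $\{|\zeta|\ge r_1\}$ the functions $S_j-s_j$ differ by $O(\nu\delta|\zeta|^{-1})$, and their first two derivatives differ by $O(\nu\delta|\zeta|^{-2})$. Since $\beta\le2$, we have $\nu|\zeta|^{-2}\le Cw$ there. Integrating $q_1-q_2$ from 0 to $\zeta$ and using $\beta>1$, we find on $D_t\cap\{|\zeta|\ge r_1\}$ that
\[
|\Delta|\le C\delta\nu\min\{|\zeta|,1+t\}\le C\delta,\qquad|\Delta'|+d^{1/2}|\Delta''|\le C\delta w .
\]
Considering the cases $|\zeta|\le1+t$ and $|\zeta|\ge1+t$ separately gives
\[
(w+|\zeta|^{-2})|\Delta|\le C\delta w .
\]
The same bounds, applied to the pair $q_j$ and $0$, show that $S_j-1/\zeta$ is uniformly small and that $|S_j'|+d^{1/2}|S_j''|\le C(w+|\zeta|^{-2})$. In particular, the $S_j$ take values in a fixed disc compactly contained in $B_{R_1}$, where $W^*$ and its derivatives are bounded.

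It follows that $g_j=S_j'W^*(S_j)$ is holomorphic in this region. From
\[
g_1-g_2=\Delta'W^*(S_1)+S_2'\big(W^*(S_1)-W^*(S_2)\big)
\]
and the derivative of this identity, we get $|g_1-g_2|+d^{1/2}|(g_1-g_2)'|\le C\delta w$.

Finally, we use \eqref{Kformula}, with $\gamma=\partial B_{R_1}$ for $|\zeta|\le1$ and $\gamma=\partial B_{r_1}$ for $|\zeta|\ge1$. Each $g_j$ is the derivative of a single-valued function, so $\oint_\gamma g_j\,d\xi=0$. Hence the Cauchy integral of $g_1-g_2$ and its derivative are at most $C\delta\nu(1+|\zeta|)^{-2}\le C\delta w$.
\end{proof}

\begin{theorem}\label{stability}
Let $a\in(-1,1)$, $R>1$ and $\beta\in(1,2]$. There are $\eps_0,C>0$ such that the following holds. If $q_0$ is holomorphic in $H_R$ and
\[
\eps:=\sup_{H_R}(1+|\zeta|)^\beta|q_0(\zeta)|\le\eps_0,
\]
then \eqref{darcy}--\eqref{bc} has an analytic solution for all $t\ge0$ with $\Omega(0)=\Omega[q_0]$. At time $t$, this solution is $C\eps(1+t)^{-\beta}$-close to the unit disc. In particular, $\Omega(t)+it$ converges to a disc as $t\to\infty$. The solution depends Lipschitz continuously on $q_0$.
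\end{theorem}

\begin{proof}
By \eqref{W}, equation \eqref{eq} can be written as
\[
q_t+imq'=\tilde N(q)',\qquad\tilde N(q)=-a(b+i)q-(1+a)K_qW .
\]
By Lemma \ref{shape}(iii), $b+i$ and $W\in H^\infty(B_{R_1})$ are Lipschitz functions of $q\in H^\infty(B_{R_1})$ that vanish at $q=0$. The norm of $q$ in that space is at most $C\nu\|q\|_t$. Since $K_0=0$, Lemma \ref{column} gives, for small $q_1$ and $q_2$,
\begin{equation}\label{Ntilde}
\|\tilde N(q_1)-\tilde N(q_2)\|_t\le C\dot\theta(t)\big(\|q_1\|_t+\|q_2\|_t\big)\|q_1-q_2\|_t .
\end{equation}

We solve
\begin{equation}\label{duhamel}
q(\zeta,t)=q_0(\zeta-imt)+\int_0^t\tilde N(q(y))'\big(\zeta-im(t-y)\big)\,dy
\end{equation}
among continuous functions, holomorphic in $\zeta\in D_t$, with the norm $\sup_t\|q(t)\|_t$. This type of norm is standard in Cauchy--Kowalevski theory \cite{Caflisch}. The first term has norm at most $C\eps$, by Cauchy's estimate and $R_2<R$.

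To bound the integral, let $\zeta\in D_t$, $0\le y\le t$ and $\zeta_y=\zeta-im(t-y)$. Then
\[
w(\zeta_y,y)=w(\zeta,t),\qquad d(\zeta_y,y)\ge d(\zeta,t)+\theta(t)-\theta(y).
\]
Suppose that $\|f(y)\|_y\le\dot\theta(y)$ for all $y$. By Cauchy's estimate, $|f^{(j)}|\le C\dot\theta\,w\,d^{1/2-j}$ for $j=1,2$. Hence
\[
\int_0^t|f^{(j)}(\zeta_y,y)|\,dy\le Cw(\zeta,t)\int_0^{\theta(t)}\big(d(\zeta,t)+x\big)^{1/2-j}\,dx .
\]
Since $\theta$ is bounded, this is at most $Cw$ for $j=1$ and $Cwd^{-1/2}$ for $j=2$.

Together with \eqref{Ntilde}, this shows that for small $\eps_0$ the right-hand side of \eqref{duhamel} is a contraction on a ball of radius $C\eps$. The fixed point depends Lipschitz continuously on $q_0$, solves \eqref{eq}, and satisfies $|q|\le C\eps(1+t)^{-\beta}$ on $B_{R_1}$. Lemmas \ref{shape} and \ref{back} now give the solution and its estimate. Since $b_0=-i$ and $\beta>1$, the function $c(t)+it$ converges.
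\end{proof}

For example, the theorem applies to $q_0=\eps(\zeta-\zeta_0)^{-2}$ with $\eps$ small, whenever $\zeta_0$ lies outside $\overline{H_1}$.

\section{Further discussion}\label{SecDisc}

We end with some comments on the scope of these results.

By \eqref{lin}, a global solution of the linearized problem at the disc requires $q_0$ to extend analytically to $H_1$. Theorem \ref{stability} asks for $H_R$ with any $R>1$, so the width in its hypothesis is sharp at the linear level. Corollary \ref{cor}(ii) shows that smallness near the drop cannot replace this hypothesis, even among global analytic solutions.

If $e\in(-1,0)$, the reflection $\zeta\mapsto\overline{S_e(\zeta)}$ maps the part of a wide half-strip outside $E_e$ back into the half-strip. This suggests the following.

\begin{conjecture}
Theorem \ref{stability} holds, for $R$ large and $\beta$ close to 1, with the disc replaced by any ellipse whose major axis is vertical and with $q_0$ replaced by $q_0-e$ in the hypothesis.
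\end{conjecture}

The difficulty is that $K_e$ is then neither small nor compact on the half-strip.

\begin{rem}
Our proof does not give $\delta$ explicitly as $|e|\to1$, so we have no rate for the growth of the perimeter in Corollary \ref{cor}(ii). A rate would follow from quantitative versions of Lemmas \ref{shape} and \ref{inverse} for thin ellipses.
\end{rem}

\begin{rem}
All our interfaces are closed curves. We do not know whether a stable graph can turn over and then remain analytic and unstable for all time. Our results also leave open the smallest slope that can lead to turning \cite{CGZ1}, and the existence of singularities with bounded slope on the whole plane when $a=0$ \cite{Zlatos}.
\end{rem}

\end{document}
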